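# Stacks with finite diagonal and quasi-projective coarse space have the resolution property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every quasi-compact algebraic stack with finite diagonal whose coarse space has an ample line bundle admits a finite flat cover by a scheme, is a global quotient stack, and has the resolution property. No smoothness, reducedness, tameness or Deligne–Mumford hypothesis is needed, and there is no base field. This answers Totaro's question for all stacks with quasi-projective coarse space. We also extend the theorem of Olander and Olsson on gerbes to non-trigonalizable bands of positive dimension.

## 1. Introduction

A vector bundle on an algebraic stack is *faithful* if the stabilizer group scheme of every geometric point acts faithfully on the fibre. A quasi-compact stack has a faithful vector bundle exactly when it is a *quotient stack* $[W/GL_n]$ with $W$ an algebraic space [EHKV, Lemma 2.12], [OO, Lemma 2.3]. A stack has the *resolution property* if every quasi-coherent sheaf of finite type is a quotient of a vector bundle. By a *finite flat cover* we mean a finite locally free surjection from a **scheme**.

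Totaro asked whether every stack with finite diagonal has the resolution property [To, Question 1]. We prove this whenever the coarse space has an ample line bundle.

**Theorem A.** *Let $\mathcal X$ be a quasi-compact algebraic stack with finite diagonal over $\mathbb Z$. Assume that its coarse moduli space is a scheme with an ample line bundle. Then:*

1. *$\mathcal X$ has a faithful vector bundle;*
2. *$\mathcal X$ has a finite flat cover by a scheme with an ample line bundle;*
3. *$\mathcal X$ has the resolution property, and $\mathcal X\cong[W/GL_n]$ with $W$ a quasi-affine scheme.*

### Previous results

Under these hypotheses the three conclusions were known to be equivalent [KV], [DHM], [To], [Gr]. They were known to hold in the following main cases.

* **Smooth Deligne–Mumford stacks.** Edidin, Hassett, Kresch and Vistoli treated the case of trivial generic stabilizer [EHKV, Theorem 2.18]. Kresch and Vistoli, using Gabber's theorem, treated generically tame stacks over a field [KV]. Bragg, Hall and Mathur removed tameness [BHM]. Olander and Olsson allowed any normal Noetherian base [OO, Theorem 1.9].
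* **Gerbes.** The case of $\mu_n$-gerbes is Gabber's theorem [dJ]. Unipotent gerbes are treated in [BHM], and gerbes banded by locally trigonalizable groups in [OO, Theorem 1.5]. The case of a finite group scheme over a field is stated in [OO, Corollary 2.9]. The argument there uses a series with quotients $\alpha_p$ and $\mu_p$, so it does not reach, for example, the Frobenius kernel of $SL_2$ for $p>2$. Olander and Olsson also report unpublished variants of their gerbe results by Česnavičius, Hall and Mathur.
* **Low dimension.** Mathur proved the resolution property for normal separated tame stacks of dimension two, without an ampleness hypothesis [Ma].

The 2026 survey [AHL, §2.1] records the smooth case as known. It lists as open whether every separated Deligne–Mumford stack is a quotient stack. The topological analogue is a theorem of Pardon [Pa].

### What is new

Theorem A removes from [OO, Theorem 1.9] the smoothness hypothesis, the Deligne–Mumford hypothesis and all conditions on the base. As far as I know, it is new even for singular Deligne–Mumford stacks over $\mathbb C$ with affine coarse space. It also removes trigonalizability from the finite case of [OO, Theorem 1.5], as the first part of the following corollary shows.

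**Corollary 1.1.**

1. *Let $S$ be a scheme with an ample line bundle and $G$ any finite locally free $S$-group scheme. Every gerbe over $S$ that is fppf locally isomorphic to $BG$ is a quotient stack and has the resolution property. It acquires a section over a finite flat cover of $S$.*
2. *For $\mathcal X$ as in Theorem A, every torsion class in $H^2(\mathcal X,\mathbb G_m)$ is the class of an Azumaya algebra.*
3. *Over a field of characteristic zero, every separated Deligne–Mumford stack of finite type with quasi-projective coarse space admits a locally closed immersion into a smooth proper Deligne–Mumford stack with projective coarse space.*

In §7 we prove a complement, Theorem B, for bands of arbitrary dimension. It contains the faithful-bundle statement of [OO, Theorem 1.5], and it applies to every affine algebraic group over a field.

We do not settle Totaro's question when the coarse space has no ample line bundle.

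### Method and credit

We construct a vector bundle that is, locally on the coarse space, of the form $R=p_*\mathcal O_Y$ for a finite flat cover $p$. This is an algebraic counterpart of asking that the fibres be multiples of the regular representation, as in [Pa]. The key property is that such a bundle *absorbs* all others: locally, $R\otimes V\cong R^{\oplus\operatorname{rk}V}$.

Absorption lets us adapt two arguments from the theory of the Brauer group. The gluing in §4 is modelled on Gabber's argument for affine schemes [Ga]. The induction in §5, which takes the kernel of a map from a direct sum to a tensor product, is modelled on de Jong's proof of Gabber's theorem [dJ].

De Jong's argument uses that twisted vector bundles on a gerbe are locally sums of one line bundle. On a general stack there is no such statement. We replace it by absorption, and we tensor our sheaves in pairs so that absorption remains available where one of them is not locally free. The proof of Theorem A does not use Gabber's theorem itself.

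## 2. Results used

**(KM)** [KM], [R1, Theorem 6.12]. A quasi-compact stack $\mathcal X$ with finite diagonal has a coarse space $\pi:\mathcal X\to X$. The algebraic space $X$ is separated, $\pi$ is a universal homeomorphism, $\pi_*\mathcal O_{\mathcal X}=\mathcal O_X$, and the formation of $X$ commutes with flat base change. If $\mathcal X$ is of finite type over $\mathbb Z$, then so is $X$, and $\pi$ is proper. If $\mathcal X$ has a finite flat cover by an affine scheme, then $X=\operatorname{Spec}\Gamma(\mathcal X,\mathcal O)$.

**(DHM)** [DHM, Corollary 4.5]; see also [OO, Theorem 2.6]. Let $\mathcal X$ be as in Theorem A. If $\mathcal X$ has a faithful vector bundle, then it has a finite flat cover by a scheme with an ample line bundle. We use this only for $\mathcal X$ of finite type over $\mathbb Z$.

**(Push)** [OO, Lemma 2.4]. Let $p:\mathcal Y\to\mathcal X$ be finite locally free and surjective. If $E$ is a nowhere zero faithful vector bundle on $\mathcal Y$, then $p_*E$ is a faithful vector bundle. If $\mathcal Y$ has the resolution property, then so does $\mathcal X$.

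**(Bass)** [Ba, Chapter IX, Proposition 4.6]. If $E$ is a vector bundle of constant positive rank on an affine scheme, there is a vector bundle $Q$ with $E\otimes Q\cong\mathcal O^{\oplus n}$ for some $n>0$.

For a morphism $U\to X$ we write $\mathcal X_U=\mathcal X\times_XU$. The next lemma is a standard step in the proof of the Keel–Mori theorem.

**Lemma 2.1.** *Let $\mathcal X$ be of finite type over $\mathbb Z$ with finite diagonal. Every point $x\in X$ has an affine étale neighbourhood $X'\to X$ such that $\mathcal X_{X'}$ has a finite flat cover by an affine scheme.*

*Proof.* We may assume that $X$ is affine. Choose a locally quasi-finite flat presentation $V\to\mathcal X$ with $V$ a scheme [R3, Theorem 7.1]. Then $V\to X$ is surjective and locally quasi-finite. By [EGA, 18.12.1] there are an étale neighbourhood $(X',x')$ of $x$ and an open subscheme $Y\subset V\times_XX'$ that is finite over $X'$ and meets the fibre over $x'$.

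The map $Y\to\mathcal X_{X'}$ is flat. It is finite, because $Y\to X'$ is finite and $\mathcal X_{X'}\to X'$ has finite diagonal. Its image is open and contains the unique point over $x'$. Now shrink $X'$ to an affine neighbourhood of $x'$ over which this map is surjective. ∎

## 3. Regular sheaves

**Throughout §§3–5**, $\mathcal X$ is of finite type over $\mathbb Z$ with finite diagonal, and its coarse space $X$ is a scheme with an ample line bundle $L$.

Thus $X$ is Noetherian, separated, Jacobson and of finite dimension. Every finite subset of an open set $U\subset X$ lies in an affine open subset of $U$. A statement about sheaves on $\mathcal X$ holds *near* $x\in X$ if it holds on $\mathcal X_U$ for some Zariski open neighbourhood $U$ of $x$.

Let $p:Y\to\mathcal X_U$ be a finite flat cover, with $U\subset X$ open. We may always arrange that its degree is constant, by taking suitable numbers of copies of $Y$ over open and closed subsets of $U$. The map $Y\to U$ is proper and quasi-finite, hence finite. Projective modules of constant rank over a semilocal ring are free. This gives:

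**(3.1)** *If $T\subset U$ is finite and $E$ is a vector bundle of constant rank on $Y$, then $E$ is free over the preimage of some affine open neighbourhood of $T$.*

**Definition.** Let $r\ge1$. A coherent sheaf $F$ on $\mathcal X$ is *$r$-regular at* $x\in X$ if there are an open neighbourhood $U$ of $x$ and a finite flat cover $p:Y\to\mathcal X_U$ of degree $r$ with
$$F|_{\mathcal X_U}\cong p_*\mathcal O_Y.$$
We write $\operatorname{Bad}(F,r)$ for the set of points of $X$ at which $F$ is not $r$-regular. It is closed by definition.

**Lemma 3.2.** *Suppose that $F$ is $r$-regular at $x$.*

1. *Near $x$, the sheaf $F$ is a faithful vector bundle of rank $r$.*
2. *If $F'$ is $r'$-regular at $x$, then $F\oplus F'$ is $(r+r')$-regular at $x$.*
3. *(Absorption.) If $V$ is locally free of rank $v\geq1$ near $x$, then $F\otimes V\cong F^{\oplus v}$ near $x$. In particular, $F\otimes V$ is $rv$-regular at $x$.*

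*Proof.* Part (1) is (Push) applied to $\mathcal O_Y$. For (2), take the disjoint union of the two covers over a common neighbourhood. For (3), use (3.1) to shrink $U$ until $p^*V$ is free. Then $p_*\mathcal O_Y\otimes V\cong p_*p^*V\cong(p_*\mathcal O_Y)^{\oplus v}$. ∎

The next lemma replaces the use of Bertini's theorem. It needs no exactness of $\pi_*$ and no assumption on residue fields.

**Lemma 3.3.** *Let $B$ and $P$ be coherent sheaves on $\mathcal X$, and let $T$ be a finite set of closed points of $X$. Suppose that $B\cong P$ near each point of $T$. Then there are an integer $N$ and a homomorphism*
$$\varphi:B\otimes\pi^*L^{-N}\longrightarrow P$$
*that is an isomorphism near each point of $T$.*

*Proof.* The sheaf $M=\pi_*\mathcal Hom(B,P)$ is quasi-coherent. The nonvanishing loci $X_s$ of sections of positive powers of $L$ form a basis of the topology of $X$. So we can choose $m>0$ and, for each $x\in T$, a section $s_x\in\Gamma(X,L^m)$ with the following properties:

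* $X_{s_x}\cap T=\{x\}$;
* there is an isomorphism $\theta_x:B\to P$ over $X_{s_x}$.

For $k$ large, each $s_x^k\theta_x$ extends to a section $\psi_x\in\Gamma(X,M\otimes L^{mk})$. Put $N=m(k+1)$ and
$$\varphi=\sum_{x\in T}s_x\psi_x\ \in\ \Gamma(X,M\otimes L^N)=\operatorname{Hom}(B\otimes\pi^*L^{-N},P).$$

Fix $x\in T$ and trivialize $L^m$ over $X_{s_x}$ by $s_x$. The sections $s_y$ with $y\ne x$ vanish at $x$. Hence $\varphi$ and $\theta_x$ agree on the fibre $\mathcal X\times_X\operatorname{Spec}\kappa(x)$. By Nakayama's lemma the support of $\operatorname{coker}\varphi$ misses this fibre. Since $\pi$ is closed, $\varphi$ is surjective near $x$. There $\theta_x^{-1}\varphi$ is a surjective endomorphism of a coherent sheaf, so it is an isomorphism. ∎

## 4. Covers near a finite set of points

Call an open set $U\subset X$ *good* if $\mathcal X_U$ has a finite flat cover. Open subsets of good open sets are good.

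**Lemma 4.1.** *Let $E$ be a vector bundle of constant rank $r\ge1$ on an affine scheme. If $E\otimes E\cong E^{\oplus r}$, then $E^{\oplus n}$ is free for some $n>0$.*

*Proof.* By (Bass), choose $Q$ with $E\otimes Q\cong\mathcal O^{\oplus n}$ and $n>0$. Then
$$E^{\oplus n}\cong E\otimes E\otimes Q\cong(E\otimes Q)^{\oplus r}\cong\mathcal O^{\oplus rn}.\qquad∎$$

**Lemma 4.2.** *Let $T_1,T_2\subset X$ be finite sets, each contained in a good open set. Then $T_1\cup T_2$ is contained in a good open set.*

*Proof.* For $i=1,2$, choose an open set $U_i\supset T_i$ and a finite flat cover $p_i:Y_i\to\mathcal X_{U_i}$ of constant degree $r_i$. Put $R_i=p_{i*}\mathcal O_{Y_i}$. By (3.1) we may assume that $U_i$ is affine and that $p_i^*R_i$ is free. The projection formula then gives
$$R_i\otimes R_i\cong R_i^{\oplus r_i}\quad\text{on }\mathcal X_{U_i}.$$

Restrict everything to $U_{12}=U_1\cap U_2$, which is affine because $X$ is separated. The schemes $Y_1$ and $Y_2$ are now finite over $U_{12}$, hence affine. Pulling back the displayed isomorphisms shows that $p_1^*R_2$ and $p_2^*R_1$ satisfy the hypothesis of Lemma 4.1. So there is a single $n>0$ for which $(p_1^*R_2)^{\oplus n}$ and $(p_2^*R_1)^{\oplus n}$ are both free. On $\mathcal X_{U_{12}}$ we obtain
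$$R_1^{\oplus nr_2}\cong p_{1*}(p_1^*R_2)^{\oplus n}\cong(R_1\otimes R_2)^{\oplus n}\cong p_{2*}(p_2^*R_1)^{\oplus n}\cong R_2^{\oplus nr_1}.$$

Use this isomorphism to glue $R_1^{\oplus nr_2}$ on $\mathcal X_{U_1}$ to $R_2^{\oplus nr_1}$ on $\mathcal X_{U_2}$. The result is a faithful vector bundle on $\mathcal X_{U_1\cup U_2}$. By (DHM), $U_1\cup U_2$ is good. ∎

**Proposition 4.3.** *Let $T$ be a finite set of closed points of $X$. Then $T$ is contained in a good open set. Consequently, there are a coherent sheaf $F$ on $\mathcal X$ and an integer $r\ge1$ with $T\cap\operatorname{Bad}(F,r)=\varnothing$.*

*Proof.* For the first assertion we may assume that $X=\operatorname{Spec}A$. For each $x\in T$ choose an étale neighbourhood $X^{(x)}\to X$ as in Lemma 2.1. After shrinking, it is standard étale [St, Tag 00UE]:
$$X^{(x)}=\operatorname{Spec}\,(A[t]/(f_x))_{h_x},\qquad f_x\text{ monic}.$$
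Choose a finite free $A$-algebra $A'$ of positive rank over which every $f_x$ is a product of monic linear factors. Put $X'=\operatorname{Spec}A'$, and let $T'\subset X'$ be the preimage of $T$, a finite set. The stack $\mathcal X'=\mathcal X_{X'}$ has coarse space $X'$ and satisfies our standing hypotheses.

Let $x'\in T'$ lie over $x$. The fibre of $X^{(x)}$ over $x$ is nonempty. So one of the chosen roots $a\in A'$ of $f_x$ has $h_x(a)\neq0$ in $\kappa(x')$. The substitution $t\mapsto a$ defines an $X$-morphism $\operatorname{Spec}A'_{h_x(a)}\to X^{(x)}$. Pulling back the cover of $\mathcal X_{X^{(x)}}$ shows that $x'$ lies in an open set that is good for $\mathcal X'$.

Apply Lemma 4.2 repeatedly to $\mathcal X'$. It shows that all of $T'$ lies in one open set $U'\subset X'$ that is good for $\mathcal X'$. Since $X'\to X$ is closed, $T$ has an open neighbourhood $U$ whose preimage lies in $U'$. Then $\mathcal X'\times_XU$ has a finite flat cover, and $\mathcal X'\times_XU\to\mathcal X_U$ is finite locally free and surjective. Hence $U$ is good.

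For the second assertion, take a finite flat cover $p:Y\to\mathcal X_U$ of constant degree $r$. Extend $p_*\mathcal O_Y$ to a coherent sheaf $F$ on $\mathcal X$ [LMB, Corollaire 15.5]. ∎

## 5. The global construction

**Theorem 5.1.** *There are a coherent sheaf $R$ on $\mathcal X$ and an integer $r\ge1$ such that $R$ is $r$-regular at every point of $X$. In particular, $R$ is a faithful vector bundle.*

*Proof.* We may assume that $X$ is nonempty. Put $d=\dim X$, and use the convention $\dim\varnothing=-1$. For $e\geq-1$ consider the following statement.

> $(\mathrm H_e)$ For every finite set $T$ of closed points of $X$, there is a pair $(F,r)$ such that $\operatorname{Bad}(F,r)$ is disjoint from $T$ and has dimension at most $e$.

Proposition 4.3 gives $(\mathrm H_d)$, and $(\mathrm H_{-1})$ gives the theorem. So we assume $(\mathrm H_e)$ for some $e\ge0$ and prove $(\mathrm H_{e-1})$. Fix $T$, and put $n=d+2$.

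**Step 1: sheaves in general position.** We choose pairs $(F_1,r_1),\dots,(F_{2n},r_{2n})$ successively, and write $Z_k=\operatorname{Bad}(F_k,r_k)$. To choose the $k$-th pair, apply $(\mathrm H_e)$ to $T$ together with one closed point on each irreducible component of each $Z_j$ with $j<k$.

Each $Z_k$ is then disjoint from $T$ and has dimension at most $e$. For $j<k$, the set $Z_k$ contains no irreducible component of $Z_j$. Hence the closed set
$$\Sigma=\bigcup_{j<k}(Z_j\cap Z_k)$$
has dimension at most $e-1$.

**Step 2: a direct sum and a tensor product.** For $1\le i\le n$ put
$$H_i=F_{2i-1}\otimes F_{2i},\qquad h_i=r_{2i-1}r_{2i},\qquad D_i=Z_{2i-1}\cup Z_{2i}.$$
Put $\rho=h_1\cdots h_n$, and define
$$P=H_1\otimes\cdots\otimes H_n,\qquad B_i=H_i^{\oplus\rho/h_i},\qquad U_i=X\setminus\Big(\Sigma\cup\bigcup_{j\ne i}D_j\Big).$$

*Claim. Let $x\in U_i$. Then:*

* *(a) $B_j$ is $\rho$-regular at $x$ for every $j\ne i$;*
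* *(b) $B_i\cong P$ near $x$.*

For $j\neq i$ we have $x\notin D_j$. By Lemma 3.2(1) and (3), $H_j$ is $h_j$-regular at $x$. Lemma 3.2(2) now gives (a).

It also follows that $V=\bigotimes_{j\ne i}H_j$ is locally free of rank $\rho/h_i$ near $x$. Since $x\notin\Sigma$, at least one of the two factors of $H_i$ is regular at $x$. Call it $F'$, and call the other factor $F''$. We know nothing about $F''$ near $x$, but absorption applies to $F'$. So near $x$ we have
$$P\cong F''\otimes(F'\otimes V)\cong F''\otimes(F')^{\oplus\rho/h_i}\cong B_i.$$
This proves (b).

**Step 3: choosing maps.** Put $C_0=X\setminus\bigcup_iD_i$. We have $\Sigma\subset\bigcup_iD_i$, and $D_i\cap D_j\subset\Sigma$ for $i\ne j$. Therefore, for every $i$,
$$T\subset C_0\subset U_i\qquad\text{and}\qquad D_i\setminus\Sigma\subset U_i.\tag{5.2}$$

For $i=1,\dots,n$ in turn, we construct a map $\varphi_i$, an open set $O_i\subset U_i$, and a closed subset $C_i$ of $C_{i-1}$. Given $C_{i-1}$, let $T_i$ be a finite set of closed points of $X$ consisting of:

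* the points of $T$;
* one point on each irreducible component of $C_{i-1}$;
* one point of $\Gamma\setminus\Sigma$ for each $e$-dimensional irreducible component $\Gamma$ of $D_i$.

Such closed points exist because $X$ is Jacobson and the sets in question are locally closed and nonempty. For the last kind, nonemptiness follows from $\dim\Sigma<e$.

By (5.2) we have $T_i\subset U_i$. By Claim (b) and Lemma 3.3, there is a map
$$\varphi_i:B_i':=B_i\otimes\pi^*L^{-N_i}\longrightarrow P$$
that is an isomorphism near each point of $T_i$. Let $O_i$ be the largest open subset of $U_i$ over which $\varphi_i$ is an isomorphism. Then $T_i\subset O_i$. Put $C_i=C_{i-1}\setminus O_i$.

Let $O=O_1\cup\dots\cup O_n$. It contains $T$. We claim that
$$\dim(X\setminus O)\le e-1.\tag{5.3}$$

The set $C_i$ contains no irreducible component of $C_{i-1}$. So $\dim C_i<\dim C_{i-1}$ unless $C_{i-1}$ is already empty. Since $\dim C_0\le d<n$, we get $C_n=\varnothing$. This means that $X\setminus O\subset\bigcup_iD_i$, a set of dimension at most $e$.

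An $e$-dimensional irreducible closed subset of $X\setminus O$ would therefore be an irreducible component of some $D_i$. But every $e$-dimensional component of $D_i$ meets $T_i\subset O$. This proves (5.3).

**Step 4: the kernel.** Define the coherent sheaf
$$K=\ker\Big(\,\sum_i\varphi_i:\ B_1'\oplus\cdots\oplus B_n'\longrightarrow P\Big).$$
Over $O_i$ the map $\varphi_i$ is an isomorphism. Hence the projection
$$K\longrightarrow\bigoplus_{j\ne i}B_j'$$
is an isomorphism over $O_i$. The line bundle $L$ is locally trivial on $X$. So Claim (a) and Lemma 3.2(2) show that $K$ is $(n-1)\rho$-regular at every point of $O_i$.

This holds for every $i$, so $\operatorname{Bad}(K,(n-1)\rho)\subset X\setminus O$. That set is disjoint from $T$, and has dimension at most $e-1$ by (5.3). This proves $(\mathrm H_{e-1})$ and completes the induction. ∎

## 6. Proofs of Theorem A and Corollary 1.1

*Proof of Theorem A.* If $\mathcal X$ is of finite type over $\mathbb Z$, then (1) is Theorem 5.1, and (2) follows by (DHM).

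In general, Rydh's approximation theorem [R2, Theorems C and D] writes $\mathcal X=\varprojlim\mathcal X_\lambda$ with affine transition maps. Each $\mathcal X_\lambda$ is of finite type over $\mathbb Z$, and is separated with affine diagonal. Its diagonal is therefore finite. Let $X_\lambda$ be its coarse space.

We check that $X=\varprojlim X_\lambda$, with affine transition maps. Fix an index $\lambda_0$. The assertion is étale local on $X_{\lambda_0}$. By Lemma 2.1 we may therefore assume that $\mathcal X_{\lambda_0}$ has a finite flat cover by an affine scheme. Pulling it back gives such covers of $\mathcal X$ and of all $\mathcal X_\lambda$ with $\lambda\ge\lambda_0$. By (KM), the coarse spaces are then the spectra of the rings of global functions. The assertion follows from $\Gamma(\mathcal X,\mathcal O)=\varinjlim\Gamma(\mathcal X_\lambda,\mathcal O)$.

Since $X$ is a scheme, $X_\lambda$ is a scheme for large $\lambda$ [R2, Theorem C(iii)]. An ample line bundle on $X$ descends to some $X_\lambda$, and it becomes ample after increasing $\lambda$ [St, Tag 09MT]. So (1) and (2) hold for some $\mathcal X_\lambda$. Both properties pull back along the affine morphism $\mathcal X\to\mathcal X_\lambda$.

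A scheme with an ample line bundle has the resolution property. So (2) and (Push) give the resolution property for $\mathcal X$. Finally, a quasi-compact quasi-separated stack with affine stabilizers and the resolution property has the form $[W/GL_n]$ with $W$ quasi-affine [To], [Gr]. ∎

*Proof of Corollary 1.1.* (1) The gerbe $\mathcal X$ is quasi-compact, has finite diagonal, and has coarse space $S$. So Theorem A applies. If $Y\to\mathcal X$ is a finite flat cover, then $Y\to S$ is surjective, proper, quasi-finite, flat and finitely presented. It is thus a finite flat cover of $S$, and $\mathcal X$ has a section over it.

(2) Let $\mathcal G\to\mathcal X$ be a $\mathbb G_m$-gerbe with torsion class, and take $Y\to\mathcal X$ as in Theorem A(2). By Gabber's theorem [dJ], $\mathcal G\times_{\mathcal X}Y$ has a nowhere zero $1$-twisted vector bundle. Its pushforward $E$ to $\mathcal G$ is again a nowhere zero $1$-twisted vector bundle. Then $\mathcal End(E)$, or its opposite, descends to the required Azumaya algebra.

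(3) Kresch proves the existence of such an immersion under the additional hypothesis that the stack is a quotient stack [Kr, Theorem 5.3]. Theorem A supplies that hypothesis. ∎

## 7. Bands of positive dimension

This section is independent of §§3–6. It adapts the method of [BHM] and [OO], using the observation that only the centre of the band needs to act in triangular form.

Let $G$ be an affine, flat, finitely presented group scheme over a scheme $S$. Let $Z_G$ be its centre, regarded as an fppf sheaf. For a gerbe $\mathcal X$ banded by $G$, the band-preserving equivalences $BG\to\mathcal X$ form a gerbe $\mathcal Z$ banded by $Z_G$ [Gi, IV.2.3, IV.3.3]. Write $\alpha\in H^2(S_{\rm fppf},Z_G)$ for the class of $\mathcal Z$.

**Theorem B.** *Suppose that $S$ has an ample line bundle. Assume that, after base change to a finite flat cover of $S$, the group $G$ has a faithful representation $V$ with a filtration by $G$-stable subbundles*
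$$0=V_0\subset V_1\subset\dots\subset V_m=V$$
*such that, for each $i$:*

* *$Z_G$ acts on $Q_i=V_i/V_{i-1}$ through a character $\chi_i:Z_G\to\mathbb G_m$;*
* *the class $\chi_i(\alpha)\in H^2(S,\mathbb G_m)$ is torsion.*

*Then $\mathcal X$ has a faithful vector bundle.*

*In particular, let $S$ be a scheme with an ample line bundle over a field $k$, and let $G$ be the base change of an arbitrary affine group scheme of finite type over $k$. If $\alpha$ is torsion, or if $S$ is regular, then $\mathcal X$ is a quotient stack.*

When every $Q_i$ is a line bundle, $G$ acts on it through a character $\psi_i$. Evaluation at the trivial torsor gives a morphism $\mathcal Z\to\mathcal X$, which identifies $\chi_i(\alpha)$ with the class of $\psi_{i*}\mathcal X$. So this special case is the faithful-bundle statement of [OO, Theorem 1.5].

We use the following extension lemma [OO, Lemma 3.7], which comes from [BHM].

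**(Ext)** Let $S$ have an ample line bundle, let $U\to S$ be faithfully flat with $U$ affine, and let $\mathcal X$ be a quasi-compact quasi-separated stack over $S$. Let $E$ and $F$ be vector bundles on $\mathcal X$. Then every extension of $F_U$ by $E_U$ on $\mathcal X_U$ is a direct summand of $E'_U$ for some vector bundle $E'$ on $\mathcal X$.

*Proof of Theorem B.* By (Push), we may assume that $V$ and its filtration exist over $S$.

By Gabber's theorem, the $\mathbb G_m$-gerbe $\chi_{i*}\mathcal Z$ has a nowhere zero twisted vector bundle. Pull it back to $\mathcal Z$. For every $S$-scheme $T$ and every $u\in\mathcal Z(T)$, this gives a nowhere zero vector bundle $W_i(u)$ on $T$, functorial in $(T,u)$.

The group $\operatorname{Aut}(u)=Z_G(T)$ acts through $\chi_i^{\pm1}$ both on $W_i(u)$ and on the bundle $u_*(Q_{i,T})$ on $\mathcal X_T$. After dualizing $W_i$ if necessary, it therefore acts trivially on
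$$u_*(Q_{i,T})\otimes_{\mathcal O_T}W_i(u).$$
Any two objects $u,u'$ are locally isomorphic. The induced isomorphisms between the displayed bundles do not depend on any choice, so they glue and satisfy the cocycle condition. These bundles thus descend to a vector bundle $F_i$ on $\mathcal X$.

Choose an fppf cover $U\to S$ with $U$ affine, and $u\in\mathcal Z(U)$ such that each $W_i(u)$ has a trivial direct summand of rank one. Identify $\mathcal X_U$ with $BG_U$ by means of $u$. Then $F_{i,U}\cong Q_{i,U}\oplus Q_i'$ for some vector bundle $Q_i'$.

We construct vector bundles $E_i$ on $\mathcal X$ such that $V_{i,U}$ is a direct summand of $E_{i,U}$. Start with $E_0=0$. If $E_{i-1,U}\cong V_{i-1,U}\oplus V'$, there is an exact sequence
$$0\to E_{i-1,U}\to V_{i,U}\oplus V'\oplus Q_i'\to F_{i,U}\to0,$$
and (Ext) produces $E_i$. The bundle $E_m$ is faithful, because $E_{m,U}$ has $V_U$ as a direct summand.

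Now suppose that $G$ comes from a field $k$. Over $\bar k$, the commutative group $Z_G$ has an eigenvector in every nonzero finite-dimensional representation [OO, Lemmas 4.1 and 4.2]. In a representation of $G$, the corresponding eigenspace is $G$-stable, since $Z_G$ is central. By induction, any faithful representation has a filtration on whose graded pieces $Z_G$ acts through characters. All these data are defined over a finite extension $k'/k$.

If $\alpha$ is torsion, then so are the classes $\chi_i(\alpha)$, and we are done. Suppose instead that $S$ is regular. Let $k_s$ be the separable closure of $k$ in $k'$. Choose a power $q$ of the characteristic exponent with $(k')^q\subset k_s$. Then each $\chi_i^q$ is defined over $k_s$, so $q\cdot\chi_i(\alpha)$ is pulled back from $H^2(S_{k_s},\mathbb G_m)$. This group is torsion because $S_{k_s}$ is regular and Noetherian [Gro, Proposition 1.4]. ∎
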